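\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathsf X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fb}{\mathfrak b}
\newcommand{\nn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title{The critical window of the random heat equation\\ in dimensions three and higher}
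\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat equation on $\Z^d$, $d\ge3$, with a multiplicative Gaussian potential, near the coupling $\beta_c$ at which homogenization breaks down. We compute the scaling limit of the moments of the solution in the critical window, and deduce sharp asymptotics on both sides of the transition. Below $\beta_c$ the tail exponent is $1+\frac2d+(\kappa+o(1))\sqrt{\beta_c-\beta}$. Above $\beta_c$ the free energy is $-\exp\{-(\frac{4\pi}{d\kappa}+o(1))/\sqrt{\beta-\beta_c}\}$, with the same $\kappa$. The proof derives the Derrida--Retaux equation from the lattice model.
\end{abstract}

\section{Introduction}

Let $\omega_n(x)$ be independent standard Gaussian variables. Our object is the equation
\begin{equation}\label{e.she}
u(n,x)=\xi_n(x)\,\frac1{2d}\sum_{|y-x|=1}u(n-1,y),\qquad \xi_n(x)=e^{\beta\omega_n(x)-\beta^2/2},\qquad x\in\Z^d,\ d\ge3 .
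\end{equation}
It is the lattice, white in time, counterpart of the random heat equation of Gu, Ryzhik and Zeitouni \cite{GRZ}. If $u(0,\cdot)=1$, then $u(n+1,x)/\xi_{n+1}(x)$ has the law of the polymer partition function
\[
W_n=E_S\Big[\prod_{k=1}^n\xi_k(S_k)\Big],
\]
where $S$ is the simple random walk. Define the free energy and the tail exponent by
\[
\ff(\beta)=\lim_n\tfrac1n\E\log W_n=\sup_n\tfrac1n\E\log W_n,\qquad p^*(\beta)=\sup\{q:\sup_n\E W_n^q<\infty\},
\]
and put $p=1+2/d$. There is $\beta_c\in(0,\infty)$ such that $\ff(\beta)<0$ exactly when $\beta>\beta_c$. Junk and Lacoin \cite{JL1,JL2,JL3} proved that at $\beta=\beta_c$
\begin{equation}\label{e.JL}
C^{-1}A^{-p}\le\Pb(W_\infty\ge A)\le\Pb(\sup_nW_n\ge A)\le CA^{-p},\qquad A\ge1 .
\end{equation}
These facts are collected in \cite[Theorems A and B]{L25}. They are the only results on polymers that we use.

\begin{theorem}\label{t.main}
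There is $\kappa=\kappa(d)\in(0,\infty)$ such that, as $\delta\downarrow0$,
\begin{equation}\label{e.main}
\log\frac1{|\ff(\beta_c+\delta)|}\sim\frac{4\pi}{d\kappa}\,\frac1{\sqrt\delta},\qquad\qquad p^*(\beta_c-\delta)-p\sim\kappa\sqrt\delta .
\end{equation}
In particular, the two phases are linked by a law with no free parameter:
\[
\lim_{\delta\downarrow0}\ \big(p^*(\beta_c-\delta)-p\big)\,\log\frac1{|\ff(\beta_c+\delta)|}=\frac{4\pi}d .
\]
\end{theorem}

Both asymptotics come from an exact description of the critical window. For real $\gamma<4\pi^2/\kappa^2$ let $\fb(\gamma)=\kappa\sqrt\gamma\cot(\kappa\sqrt\gamma/2)$. Thus $\fb(0)=2$, and $\cot$ becomes $\coth$ for $\gamma<0$.

\begin{theorem}\label{t.window}
There is $c_0=c_0(d)\in(0,\infty)$ with the following property. Let $n\to\infty$, $L=\frac d2\log n$, and suppose that $(\beta-\beta_c)L^2\to\gamma<4\pi^2/\kappa^2$ and $(q-p)L\to\zeta<\fb(\gamma)$. Then
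\[
\frac{\E W_n^q}{L}\longrightarrow\frac{c_0}{\fb(\gamma)-\zeta}.
\]
\end{theorem}

The constants $\kappa$ and $c_0$ are identified in \eqref{e.const} below in terms of the model at $\beta_c$. They are not explicit.

\subsection{Background and related problems}

The Edwards--Wilkinson limit is proved in \cite{GRZ} for small coupling, and the approach to strong disorder is left aside there. For noise that is white in time, the Gaussian limit extends to the whole $L^2$ regime \cite{CNN,LZ}. Beyond that regime the size of the fluctuations is dictated by $p^*$, both for the heat equation \cite{J22} and for the KPZ equation \cite{JN}. The point $\beta_c$ is where homogenization ends and the KPZ interface starts to move slower than its annealed speed.

Junk and Lacoin \cite{JL2} asked how $\ff$ behaves at $\beta_c$, and conjectured that $\E W_n^p=n^{o(1)}$ there. The closest earlier result is due to Lacoin \cite{L25}: $\ff(\beta_c+\delta)$ vanishes faster than any power of $\delta$. He conjectured a behavior $\exp(-\delta^{-a+o(1)})$ for some $a=a(d)$, and noted that no better upper bound and no lower bound on $|\ff|$ were known. For $p^*$, continuity at $\beta_c$ was known \cite{J23,JL2}. For the case $d=2$, where $\beta_c=0$, see \cite{BN} and the references there.

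We treat only the Gaussian lattice model \eqref{e.she}. We expect the same theorems for other environments and for the equation of \cite{GRZ}, but we do not prove this.

\subsection{Connections to the Derrida--Retaux model}

Near $\beta_c$, large values of $W_n$ are produced by rare localized bursts. Put $s=\frac d2\log n$. Let $f(s,y)e^{-py}dy$ be the intensity, per unit of $s$, of bursts that multiply the total mass by $e^y$. As $s$ grows, bursts are diluted, and pairs of bursts combine into one. This suggests
\[
\partial_sf=\partial_yf+f*f,\qquad y>0 .
\]
Derrida and Retaux \cite{DR} introduced this equation in a toy model of depinning. They found its exponential solutions and predicted an essential singularity. For their recursion, the exponent $1/2$ was proved in \cite{CDDHLS}. Scaling functions are studied in \cite{CDDS}, and solvable variants in \cite{HMP,AHM}. The idea of following the first and third moments of $f$ comes from this literature. In Laplace variables the equation is the Riccati equation of a Weyl function, as in \cite{Simon}.

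The main work here is to derive this equation, and its linearization in $\beta$, with errors that are summable over dyadic ranges of $s$. We look at the polymer from a marked point and tilt the environment by the $q$-th power of the mass passing through that point. The tilted environment loses its memory quickly in $s$. We then classify the limits by Liouville's theorem, and identify their parameters through conserved quantities.

Several tools are adapted from earlier work. The stopping arguments follow \cite{J21,JL2}. Erasing a slab of noise is an idea of \cite{J23}, and the recursive bound on point-to-point moments is a finite-size form of the one in \cite{JL4}. The change of measure and coarse graining in the appendix follow \cite{L10,JL1}.

\medskip
{\bf Organization of the paper.} Section~\ref{s.prelim} gives the marked-point representation and some a priori bounds. Section~\ref{s.proof} proves the theorems, assuming Propositions~\ref{p.flow} and~\ref{p.aux}. Section~\ref{s.tilt} studies the tilted environment, and Section~\ref{s.props} proves the two propositions. The appendix contains three technical lemmas.

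\section{Preliminaries: a marked point and a priori bounds}\label{s.prelim}

Throughout, $\alpha=2/d$, $\beta\in[\beta_c/2,2\beta_c]$, and $q=p+z$ lies in a fixed compact subset of $(1,2)$. To a \emph{scale} $s$ we attach the time $T(s)=e^{\alpha s}$ and the ball $B_s=\{|x|\le e^{s/d}\}$, whose volume is of order $e^s$. We ignore rounding, and we ignore sites excluded by parity. Let
\[
\chi_n=\E W_n^q,\qquad\chi(s)=\chi(s,z)=\chi_{T(s)},
\]
interpolated linearly in $n$. This function is nondecreasing in $s,z,\beta$ and log-convex in $z$.

Let $G$ be the transition matrix of $S$, $g_n=\one_0G^n$, $\cZ_{m,n}=G\xi_{m+1}\cdots G\xi_n$ and $\cZ_n=\cZ_{0,n}$. For a row vector $\mu\ge0$ write $\mu_n=\mu\cZ_n$ and $Z_n(\mu)=|\mu_n|$, where $|\cdot|$ is the $\ell^1$ norm. The symbol $\|\cdot\|$ is the $L^q$ norm in all variables, a free lattice variable being integrated against counting measure. By the local limit theorem,
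\begin{equation}\label{e.g}
\|g_n\|^q=\big(C_d+O(|z|+n^{-c})\big)\,n^{-1}e^{-zs},\qquad n=T(s).
\end{equation}
We let $\xi_n(x)$ grow from $1$ as a geometric Brownian motion during $(n-1,n]$. Then $Z(\mu)$ is a continuous martingale in real time. \emph{Switching off} the noise at some times is a conditional expectation, so it decreases convex functionals. The same is true of lowering $\beta$.

A \emph{terminal field} of length $n$ is one of
\[
\text{(m)}\ \ \nu=\cZ_n1,\qquad\text{(p)}\ \ \nu=\cZ_nG(\cdot,x'),\qquad\text{(s)}\ \ \nu=\cZ_nG^j(\cdot,x'),\ \ j\ge n .
\]
In cases (p) and (s), $\E$ includes the sum over $x'$. Take independent fields $U,\xi,V$ on $\Z^d$, with $U$ a terminal field. We use two settings, indexed by $k$.
\begin{itemize}
\item For $k=2$, $\xi$ is one layer of weights and $V$ has type (m).
\item For $k=1$, $V=1$ and $\xi$ is a layer grown up to a single uniform time $\phi\in(0,1)$.
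\end{itemize}
Put
\[
a=U(0)\xi(0)V(0),\qquad b_r=\sum_{y\in B_r}U(y)\xi(y)V(y),\qquad\theta_r=\frac a{b_r}\quad(r\le\infty),\qquad d\Q=\frac{a^q\,d\Pb}{\E a^q}.
\]

\begin{lemma}\label{l.rep}
With $U$ of type (p) and length $n$,
\begin{align}
\chi_{n+1}-\chi_n&=\tfrac12q(q-1)\beta^2\;\E a^q\;\Q\theta_\infty^{2-q}&&(k=1),\label{e.dn}\\
\partial_\beta\chi_N&=q(q-1)\beta\sum_{n<N}\E a^q\;\Q\theta_\infty^{2-q}&&(k=2,\ V\text{ of length }N-n-1).\label{e.db}
\end{align}
\end{lemma}
\begin{proof}
It\^o's formula and Gaussian integration by parts give sums over sites of $\E[P^2W^{q-2}]$, where $P$ is the mass of the paths through the site. Move the site to the origin and reverse time before it. Then $P=a$ and $W=b_\infty$.
\end{proof}

In the rest of this section $X=2\chi_N$, and all times are at most $N$.

\begin{lemma}\label{l.stop}
(i) $\E W_N^{q+c/X}\le CX$.
(ii) $\E\log Z_n(\mu)\ge-X^C$ if $|\mu|=1$.
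(iii) The contribution to $W_n$ of a set $A$ of paths has norm at most $CX\,P_S(A)^{c/X}$.
\end{lemma}
\begin{proof}
Start $Z$ from any probability measure at any real time. Its final value is dominated in convex order by $\xi W_N$, with $\xi$ an independent weight. Let $\pi(y)$ be the supremum of $e^{qy}\Pb(\sup Z\ge e^y)$ over all such starts. By continuity and the strong Markov property, $\pi$ is submultiplicative. Doob's inequality gives $\Pb(\sup Z\ge A)\le\frac2A\E(\xi W_N-A/2)_+$, so $\int_0^\infty\pi\le C_0X$. Hence $\pi(y_0)\le1/2$ for some $y_0\in[2C_0X,4C_0X]$. It follows that $\int_0^\infty e^{y/(2y_0)}\pi(y)dy\le CX$, which is (i).

By optional stopping and H\"older's inequality, $Z$ stays above $1/2$ with probability at least $X^{-C}$. Iterating, $\Pb(\inf Z\le2^{-j})\le(1-X^{-C})^j$, which gives (ii). For (iii), interpolate between $L^1$ and (i).
\end{proof}

\begin{lemma}\label{l.slab}
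Let $\nu(y)$ be elements of an $L^q$ space, independent of the noise up to time $m'$. Put $\|\nu\|_*=\sup_y\|\nu(y)\|$ and $R=(\mu_{m'}-\mu_mG^{m'-m})\nu$. With $\sigma=2-2/q$,
\begin{align}
\|R\|^q&\le C\|\nu\|_*^q\sum_{m\le n<m'}\|\mu_n\|^q,\label{e.slab1}\\
\|R\|&\le C\|\nu\|_*\,\|Z_{m'}(\mu)-Z_m(\mu)\|^{\sigma}\,\|Z_{m'}(\mu)\|^{1-\sigma}.\label{e.slab2}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{e.slab1}, reveal the weights one by one and apply the von Bahr--Esseen inequality. For \eqref{e.slab2}, view $\nu\mapsto R$ as a linear map from $\ell^\infty(L^r)$ to $L^q(\Pb;L^r)$. For $r=1$ its norm is at most $2\|Z_{m'}\|$. For $r=2$, $R$ is a Hilbert-valued stochastic integral. Its bracket is at most $\sup_y\|\nu(y)\|_2^2$ times the bracket of $Z$ on $(m,m']$. By the Burkholder--Davis--Gundy inequalities the norm is at most $C\|Z_{m'}-Z_m\|$. Complex interpolation to $r=q$ concludes.
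\end{proof}

\begin{lemma}\label{l.p2p}
If the law of a kernel $\mathcal K\ge0$ is translation invariant, then $\|f\mathcal K\|\le\|(1\mathcal K)(0)\|\,\|f\|$ for deterministic $f\ge0$. Moreover $\|\one_0\cZ_n\|\le X^C\|g_n\|$.
\end{lemma}
\begin{proof}
For the first claim, sum the inequality $(f\mathcal K)^q\le(1\mathcal K)^{q-1}(f^q\mathcal K)$ and translate. For the second, let $\mathfrak m_n=\|\one_0\cZ_n\|/\|g_n\|$, and cut $(n/4,n/2]$ into about $1/\eta$ equal intervals. By the Burkholder and Minkowski inequalities, the squared norms of the increments of $W$ over these intervals sum to at most $CX^2$. So one increment has norm at most $CX\eta^{1/2}$. Switch off that interval, using \eqref{e.slab2}, and bound what remains by the first claim. This gives
\[
\mathfrak m_n\le CX^2\eta^{-C}+CX\eta^{\sigma/2}\max_{n'<n}\mathfrak m_{n'} .
\]
For $n\le8/\eta$ the same bound follows from the first claim alone. Take $\eta=X^{-C'}$ with $C'$ large and use induction on $n$.
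\end{proof}

Since $\theta_\infty\le1$, \eqref{e.dn} now gives the crude bound
\begin{equation}\label{e.crude}
\partial_s\chi(s)\le(2\chi(s))^Ce^{-zs}.
\end{equation}

\section{Proof of Theorems~\ref{t.main} and~\ref{t.window}}\label{s.proof}

\subsection*{The flow}

Let $w=w(t)=\exp(2\sqrt{\log t})$. Given a constant $M$, call $(t,t',z)$ \emph{admissible} if
\[
t<t'\le Mt,\qquad|z|\le M/t,\qquad\chi(t',z)\le\min\{e^{\sqrt w},\ w\chi(t,z)\}.
\]
The next two propositions are proved in Section~\ref{s.props}. The exponent $\varrho>0$ depends only on $d$, and may decrease from line to line. The scale $t$ is large, depending on $M$.

\begin{proposition}\label{p.flow}
For each $s$ there are positive measures on $[0,\infty)$, with Laplace transforms $F(s,z)$ and $H(s,z)$ defined with the kernel $e^{zy}$, that depend continuously on $\beta$. There are also positive measures $\Lambda_1,\Lambda_2$ on the axis of scales, independent of $z$, such that the following holds. If $(t,t',z)$ is admissible, then $\partial_s\log\chi\le t^{-1+o(1)}$ on $[t+t/w,t']$, and for $t+t/w\le s<s'\le t'-t^{1-\varrho}$,
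\begin{align}
\log\frac{\chi(s')}{\chi(s)}&=\int_s^{s'}F+O(t^{-\varrho}),\label{e.f1}\\
F(s')-F(s)&=\int_s^{s'}(F-z)F-\Lambda_1(s,s']+O(t^{-1-\varrho}),\label{e.f2}\\
H(s')-H(s)&=\int_s^{s'}(2F-z)H-\Lambda_2(s,s']+O(t^{-\varrho}H^*+t^{-10}).\label{e.f3}
\end{align}
Here $H^*$ is the supremum of $H$ on $[s-t^{1-\varrho},s']$. At $z=0$ we have $H^*\ge cF(s)-t^{-10}$. For $z\ge0$ and large $s$ we have $H(s,z)\le C\chi(2s,z)^2$.
\end{proposition}

Call $\beta$ \emph{regular up to} $L$ if $\chi(t,0)\asymp t$ on $[1,L]$, with fixed constants. Let $\X_s=g_{T(s)}\cZ_{T(s)}1$ be the partition function started from a diffuse profile.

\begin{proposition}\label{p.aux}
(a) For every $C_0$ there is $C_1$ such that, if $C_1\le zt\le M$ and $\chi(2t,z)\le\min\{Mt,C_0\chi(t,z)\}$, then $\sup_s\chi(s,z)<\infty$.

(b) Let $\beta$ be regular up to $8t$, and suppose $H(s,0)\le Cs$ on $[1,2t]$. Then for $|z|\le1/(tw)$,
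\[
\partial_\beta\log\chi(t,z)=\int_1^tH(s,z)\,ds+O(t^{2-\varrho}).
\]

(c) Let $(t,t',z)$ be admissible and $s\in[t+2t/w,t'-t/w]$. With extrema over $|r-s|\le t^{1-\varrho}$, and $c,C$ depending only on $d$,
\[
c\min F(r,z)-O(t^{-1-\varrho})\le\E\X_s^q-1\le C\max F(r,z)+O(t^{-1-\varrho}).
\]
\end{proposition}

\subsection*{The order of the critical moment}

\begin{lemma}\label{l.crit}
At $\beta_c$ we have $\chi(t,0)\asymp t$ for $t\ge1$.
\end{lemma}
\begin{proof}
Suppose the lower bound fails. For small $\eta$, let $2t$ be the first scale with $\chi(2t,0)=2\eta t$; then $t\ge1/(2\eta)$. For $z=C_1/t$, Lemma~\ref{l.stop}(i) gives $\chi(2t,z)\le C_0\eta t\le C_0\chi(t,z)$, with $C_0$ absolute. By Proposition~\ref{p.aux}(a), $p^*(\beta_c)>p$. This contradicts \eqref{e.JL}.

For the upper bound, \eqref{e.JL} and Lemma~\ref{l.stop}(i) give
\begin{equation}\label{e.sat}
c\min\{L,\chi(s,0)\}\le\chi(s,-1/L)\le CL .
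\end{equation}
Fix a large $R$, and define $t_j$ by $\chi(t_j,0)=L_j:=R^j$. By the lower bound, $t_j\le CL_j$. Lemma~\ref{l.entry} gives arbitrarily large $t$ with $\log\chi(t,0)\le\frac12\sqrt{w(t)}$. At most $\sqrt w$ of the $t_j$ lie below such a $t$. Hence there are arbitrarily large $j$ with
\begin{equation}\label{e.ind}
t_j-t_{j-1}\ge\frac{t_j}{10\sqrt{w(t_j)}},\qquad\log L_j\le\tfrac23\sqrt{w(t_j)} .
\end{equation}
We claim that \eqref{e.ind} implies $t_{j+1}-t_j\ge\eta L_j$, for a fixed small $\eta$. Then \eqref{e.ind} holds for $j+1$, and the upper bound follows by induction.

Suppose $t_{j+1}-t_j<\eta L_j$. Let $F_1$ and $F_2$ denote $F$ at $z=-1/L_{j+1}$ and $z=-1/L_j$. By \eqref{e.sat} and \eqref{e.ind}, admissible triples cover $I=[t_j,t_j+L_j]$ for both values of $z$. From \eqref{e.f1} and \eqref{e.sat},
\[
\int_{t_j}^{t_{j+1}}F_1\ge\log R-C,\qquad\int_IF_1\le\log R+C,\qquad\int_IF_2\le C .
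\]
If $R$ is large, there is therefore $s_0\in[t_j,t_{j+1}]$ with $(F_1-F_2)(s_0)\ge1/(\eta L_j)+s_0^{-1-\varrho/2}$. Subtract the two equations \eqref{e.f2}. The term $\Lambda_1$ cancels, and $F_1\ge F_2$. So after $s_0$ the difference $F_1-F_2$ drops by at most $C/L_j+Cs_0^{-1-\varrho}$. Thus $\int_IF_1\ge1/(4\eta)$, which is impossible for small $\eta$.
\end{proof}

\subsection*{Conserved quantities}

Let $\beta$ be regular up to $L$. By Lemma~\ref{l.stop}(i) and log-convexity, $\chi(t,z)\asymp t$ for $t\le L$ and $-M/t\le z\le c/t$. So Proposition~\ref{p.flow} applies on every dyadic range. Since $\int_t^{2t}F\le C$, Gronwall's inequality in \eqref{e.f2} gives
\begin{equation}\label{e.Fbd}
F(t,z)\le C/t,\qquad\Lambda_1[t,2t]\le C/t .
\end{equation}
As $F$ and $\chi$ are Laplace transforms, $F$ and $1/\chi$ are analytic and $O(1/t)$ in a disc $|z|\le c/t$. An analytic function that is bounded in a disc and $O(t^{-\varrho})$ on its real diameter is $O(t^{-c\varrho})$ in half the disc. We may therefore differentiate our identities in $z$, after decreasing $\varrho$.

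For $H$ we use the smaller disc $|z|\le1/(tw)$. In it $|H(t,z)|\le CH(t,0)+t^{-10}$, because $H(t,c/t)\le Ct^2$. Define
\[
\D(t,z)=\frac{F(t,z)-F(t,-z)-z}{\chi(t,z)\chi(t,-z)},\qquad\D_i(t)=\partial_z^i\D(t,0),\qquad\J(t)=\frac{\partial_zH(t,0)}{\chi(t,0)^2}.
\]

\begin{lemma}\label{l.cons}
At $\beta_c$ the limits $\D_3^\infty=\lim\D_3(t)$ and $\J^\infty=\lim\J(t)$ exist, and $\J^\infty\in(0,\infty)$. Let $L\to\infty$, let $\beta$ be regular up to $L$, and let $(\beta-\beta_c)L^2$ stay bounded. Then
\[
\D_3(L/2)\to\D_3^\infty,\qquad L^2\big(\D_1(L/2)-2\J^\infty(\beta-\beta_c)\big)\to0 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1.} Put $F_\pm=F(\cdot,\pm z)$ and $D=F_+-F_--z$. By \eqref{e.f2}, $D$ solves $\partial_sD=(F_++F_-)D$ up to an integrated error $O(t^{-1-\varrho})$. By \eqref{e.f1}, $\D$ changes by $O(t^{-3-\varrho})$ on $[t,2t]$. So $\D_3$ changes by $O(t^{-\varrho})$, and $\D_1$ by $O(t^{-2-\varrho})$. These errors are summable, and $\D_3(t)$ is continuous in $\beta$ for fixed $t$. This proves the claims on $\D_3$.

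Let $\Delta=2\partial_zF(\cdot,0)-1=\D_1\chi^2$. Then
\begin{equation}\label{e.Delta}
\Delta(t)=\D_1(L/2)\,\chi(t,0)^2+O(t^{-\varrho}),\qquad\D_1(L/2)=O(L^{-2}).
\end{equation}
At $\beta_c$ we may let $L\to\infty$, and get $\Delta=O(t^{-\varrho})$. Since $\partial_z^2F\le Ct$, the Cauchy--Schwarz inequality then gives $F(t,0)\ge c/t$ at $\beta_c$.

\emph{Step 2.} Fix $\iota>0$ with $(1-\iota)(2+\varrho)>2$, and consider $t\le8L^{1-\iota}$. There $\Delta=O(t^{-\varrho'})$ for some $\varrho'\in(0,\varrho)$. Put $h(t)=t^{-1}\sup_{[t/2,t]}H(\cdot,0)$. By \eqref{e.f3}, $H^*\le Cth(t)$ on $[t,4t]$. In this step we omit additive errors $O(t^{-8})$, which will be seen to be harmless. Differentiating \eqref{e.f3} at $z=0$ shows that $\partial_zH$ has $s$-derivative $2F\partial_zH+\Delta H$, up to the error terms. Hence, after decreasing $\varrho'$,
\begin{equation}\label{e.J1}
|\J(s)-\J(t)|\le Ct^{-\varrho'}h(t),\qquad s\in[t,4t].
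\end{equation}
Next take $z=-M/t$, with $M$ so large that $|z|\ge2F(\cdot,0)+1/t$ on $[t,2t]$. The function $E=H(\cdot,0)-H(\cdot,z)$ is nonnegative, and $E(t)\le|z|\partial_zH(t,0)\le Ct\J(t)$. By \eqref{e.f3}, $\partial_sE\le|z|E-H(\cdot,0)/t$ up to the error terms. So $H(s,0)\le Ct(\J(t)+t^{-\varrho}h(t))$ for some $s\in[t,2t]$. Using \eqref{e.f3} once more,
\begin{equation}\label{e.J2}
h(4t)\le C\J(t)+Ct^{-\varrho}h(t).
\end{equation}

At $\beta_c$ we have $h(t)\ge ct^{-2}$, by Step 1 and the lower bound on $H^*$. So there are arbitrarily large $t_0$ with $h(4t_0)>h(t_0)/32$. For such $t_0$, \eqref{e.J2} gives $\J(t_0)\ge ch(t_0)\ge ct_0^{-2}$, and this persists for $\beta$ near $\beta_c$. Induction in \eqref{e.J1} and \eqref{e.J2} along $t=4^jt_0$ yields
\[
h(t)\le C\J(t_0),\qquad|\J(t)/\J(t_0)-1|\le Ct_0^{-\varrho'} .
\]
Therefore $\J^\infty$ exists and is positive. Also $H(t,0)\le Ct$, and $\J(t)\to\J^\infty$ as $t\to\infty$ and $\beta\to\beta_c$ within our range of $t$.

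\emph{Step 3.} Take $t=L^{1-\iota}$. By monotonicity, every coupling between $\beta_c$ and $\beta$ is regular up to $L$. For these couplings Proposition~\ref{p.aux}(b) gives $\partial_\beta\log\chi(s,0)\le Cs^2$. So for $s\le t$, $\chi(s,0)$ is the same for all of them up to a factor $1+o(1)$. Differentiating (b) in $z$,
\[
\partial_\beta\partial_z\log\chi(t,0)=(\J^\infty+o(1))\int_1^t\chi^2 .
\]
On the other hand, \eqref{e.f1} and \eqref{e.Delta} give
\[
\partial_z\log\chi(t,0)=\frac t2+\frac12\D_1(L/2)\int_1^t\chi^2+O(t^{1-\varrho}),
\]
and the middle term is absent at $\beta_c$. Comparing, $\D_1(L/2)=(2\J^\infty+o(1))(\beta-\beta_c)+O(t^{-2-\varrho})$. The last error is $o(L^{-2})$ by the choice of $\iota$.
\end{proof}

\subsection*{Proof of Theorem~\ref{t.window}}

Let $z_0=q-p$, and let $C_1$ be a large constant. Let $t^*$ be the first $t\in[1,L]$ with $\chi(t,z_0)/t\notin(1/C_1,C_1)$, and $t^*=L$ if there is none. By Lemma~\ref{l.crit} and continuity, $t^*\to\infty$. As before, $\chi(t,z)\asymp t$ for $t\le t^*$ and $-M/t\le z\le z_0+c/t$, and \eqref{e.Fbd} holds in this range. In particular $\beta$ is regular up to $ct^*$.

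Pass to a subsequence along which $t^*/L\to\tau^*\in[0,1]$, and put $\zeta^*=\zeta\tau^*$. By \eqref{e.f1}, \eqref{e.f2} and Helly's theorem, we may assume that the limits
\[
N(\tau,z)=\lim\frac{t^*}{\chi(\tau t^*,z/t^*)},\qquad\hat F(\tau,z)=\lim t^*F(\tau t^*,z/t^*),\qquad\hat\Lambda(d\tau)=\lim t^*\Lambda_1(t^*d\tau)
\]
exist for $0<\tau<1$ and real $z\le\zeta^*+c/\tau$. The slope bound in Proposition~\ref{p.flow} extends the first limit continuously to $\tau=1$. We have $\partial_\tau N=-\hat FN$, and \eqref{e.f2} becomes linear:
\begin{equation}\label{e.lin}
\partial_\tau^2N+z\,\partial_\tau N=\hat\Lambda N,\qquad\hat\Lambda[\tau,1)\le C/\tau .
\end{equation}

For small $\tau_1$ and complex $|z|\le c/\tau_1$, $N(\tau_1,\cdot)$ is analytic, with $|N|\le C/\tau_1$ and $|\partial_\tau N|\le C/\tau_1^2$. Solving \eqref{e.lin} from $\tau_1$ and letting $\tau_1\to0$ shows that each $N(\tau,\cdot)$ is entire. To bound it for large $|z|$, take $\tau_1=c/|z|$.
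\begin{itemize}
\item If $\operatorname{Re}z\ge\zeta^*$, the Duhamel kernel $(1-e^{-z\tau})/z$ is $O(1/|z|)$. Gronwall's inequality gives $|N|\le C|z|$.
\item If $\operatorname{Re}z<\zeta^*$, then $|\hat F(\cdot,z)|\le\hat F(\cdot,\zeta^*)$, since $\hat F$ is the Laplace transform of a measure on $[0,\infty)$. So $|N(\tau,z)|\le|N(\tau_1,z)|\,N(\tau_1,\zeta^*)/N(\tau,\zeta^*)\le C|z|^2$.
\item If $z<\zeta^*$ is real, then $0<N(\tau,z)\le N(\tau_1,z)\le C|z|$.
\end{itemize}
By Liouville's theorem, $N=n_0(\tau)-n_1(\tau)z$. Inserting this in \eqref{e.lin} gives $n_1'=0$, $\hat\Lambda n_1=-n_0'$ and $n_0''=\hat\Lambda n_0$. Since $n_0\to\infty$ as $\tau\to0$, we have $n_1\ne0$, and positivity forces $n_1>0$. With $c_0=1/n_1$ and $b=n_0/n_1$, we get $b''=-bb'$ and $b(0+)=\infty$. Thus, for some real number $k^2$,
\begin{equation}\label{e.sol}
N=\frac{b-z}{c_0},\qquad\hat F=\frac{b^2+k^2}{2(b-z)},\qquad b=k\cot\frac{k\tau}2 .
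\end{equation}
The rescaled limit of $\D$ is then $z(k^2+z^2)/c_0^2$. Lemma~\ref{l.cons} identifies the parameters:
\begin{equation}\label{e.const}
c_0^2=6/\D_3^\infty,\qquad k^2=\kappa^2\gamma(\tau^*)^2,\qquad\text{where }\kappa^2:=2c_0^2\J^\infty>0 .
\end{equation}
In particular $c_0$ and $\kappa$ depend only on $d$, and
\[
\chi(t^*,z_0)/t^*\to c_0\big/\big(\fb(\gamma(\tau^*)^2)-\zeta\tau^*\big).
\]
The denominator is positive and continuous in $\tau^*\in[0,1]$, because $\fb(\gamma\tau^2)/\tau$ decreases in $\tau$. If $C_1$ is large enough, the limit lies strictly inside $(1/C_1,C_1)$. So $t^*=L$ eventually, and the theorem follows. \qed

\subsection*{Proof of Theorem~\ref{t.main}}

Let $L=\delta^{-1/2}$.

\emph{The free energy.} Let $\beta=\beta_c+\delta$. Fix $\tau\in(\pi/\kappa,2\pi/\kappa)$, so that $b=\kappa\cot(\kappa\tau/2)<0$. For $\zeta<b$, Theorem~\ref{t.window} gives $\chi(\tau L,\zeta/L)=O(L)$. By Lemma~\ref{l.stop}(ii),
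\begin{equation}\label{e.up}
|\ff(\beta)|\le L^C/T(\tau L).
\end{equation}

For the converse let $\X=\X_{\tau L}$. Taylor's formula gives $\E\X^q-1=q(q-1)\int e^{zy}\A_0(y)dy$, where
\[
\A_0(y)=e^{\alpha y}\E(\X-e^y)_+\ \ (y>0),\qquad\A_0(y)=e^{\alpha y}\E(e^y-\X)_+\ \ (y<0).
\]
The limit $\hat F$ in \eqref{e.sol} is continuous, so by \eqref{e.f2} the convergence to it is locally uniform. Proposition~\ref{p.aux}(c) shows that for each fixed $x>0$ and small $\delta$,
\[
\Phi(x):=L\int e^{(b-x)y/L}\A_0(y)\,dy\asymp\frac{b^2+\kappa^2}x,
\]
with constants depending only on $d$. The range $y\le c'L/x$ contributes at most $e\,\Phi(x+x/c')$ to $\Phi(x)$. The range $y\ge C'L/x$ contributes at most $e^{-C'/2}\Phi(x/2)$. So the range between carries half of $\Phi(x)$, for suitable $c'$ and $C'$. Since $b<0$, there is $h\asymp L/x$ with
\[
h\int_h^{2h}\A_0\ge c\,b^2/x^2 .
\]
Take $x=\eta|b|$, with $\eta=\eta(d)$ small. Lemma~\ref{l.double} gives $|\ff(\beta)|\ge c/T(\tau L+CL/|b|)$. As $\tau\uparrow2\pi/\kappa$ we have $|b|\to\infty$. Together with \eqref{e.up}, this proves the first half of \eqref{e.main}.

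\emph{The tail exponent.} Let $\beta=\beta_c-\delta$. For $\zeta\le\kappa$ and every $\tau>0$, Theorem~\ref{t.window} gives
\[
\chi(\tau L,\zeta/L)/L\to c_0\big/\big(\kappa\coth(\kappa\tau/2)-\zeta\big).
\]
If $0<\zeta<\kappa$ and $\tau$ is large, Proposition~\ref{p.aux}(a) applies with $t=\tau L$ and $C_0=2$. Hence $p^*\ge p+\zeta/L$. If $\zeta=\kappa$, the limit is unbounded in $\tau$. By Lemma~\ref{l.tail}, this rules out $p^*>p+(\kappa+\eta)/L$ along any sequence $\delta\to0$, for any $\eta>0$. \qed

\section{The tilted environment}\label{s.tilt}

In this section and the next, $t$ is large, $|z|\le M/t$, and $X=2\chi_N\le2e^{\sqrt w}$, where $N$ is the largest time considered. All scales lie in $[t/2,t\log^2t]$, except that a field of type (m) may be longer. On this range $w$ varies by a factor $1+o(1)$, which we ignore. Put $\ell=w^4$.

A quantity is \emph{negligible}, written $\nn$, if it is $O(e^{-cw})$. This is unaffected by factors $X^C$, $t^C$ or $e^{|z|s}$. The symbol $\eps$ stands for $O(t^{-c})$ with $c=c(d)$. We write $Z[r]$, $\mu[r]$ and $\F[r]$ for the mass, the measure and the $\sigma$-field at time $T(r)$.

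An interval of scales is \emph{quiet} if $\chi$ grows by a factor at most $1+t^{-1/2}$ on it. Unless we say otherwise, each statement makes the following assumptions.
\begin{itemize}
\item The range of scales it involves, enlarged by $10w$, is quiet.
\item The terminal field extends beyond that enlarged range. The scales in between need not be quiet.
\item For a field of type (p) or (s) and length $T(s)$, the interval $[s-10w,s]$ is quiet.
\end{itemize}

We use the convexity inequality of \cite{RX}: for a conditional expectation $f'$ of $f$,
\begin{equation}\label{e.RX}
(q-1)\|f-f'\|^2\le\|f\|^2-\|f'\|^2 .
\end{equation}

\subsection{Factorization of norms}

Call $\mu\ge0$ \emph{localized at scale} $r$ if $\sum_x|x|\mu(x)\le e^{r/d}|\mu|$. Two operations will be used repeatedly.

\textbf{(T)} Switching off a thin interval $(m,m']$, with $m'-m\le e^{-cw}m$, changes $\mu_{m'}\nu$ by at most $\nn|\mu|\,\|\nu\|_*$ in norm. This follows from \eqref{e.slab1}, Lemma~\ref{l.p2p} and \eqref{e.g}. For $n\ge2m'$ it also changes $\mu_n$ by at most $\nn|\mu|$ in expected $\ell^1$ norm. To see this, take $\mu=\one_0$ and $\nu=\cZ_{m',2m'}$. Use H\"older's inequality in the ball of radius $w\sqrt{m'}$, and first moments outside it. Later evolution does not increase the expected $\ell^1$ norm.

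\textbf{(S)} Let $\mu$ be localized at scale $r$, and let $\sigma\ge T(r+w)$. Then $\mu[r]G^\sigma\nu=Z[r]\,g_\sigma\nu$, up to $\nn|\mu|\,\|\nu\|_*$ in norm. Indeed $|G^\sigma(x,\cdot)-g_\sigma|\le C|x|/\sqrt\sigma$, and $\|\sum_x|x|\mu[r](x)\|\le X^Ce^{r/d}|\mu|$ by Lemma~\ref{l.stop}(iii).

\begin{lemma}\label{l.norm}
(a) For every $\mu\ge0$ and $r\le r'$, with no quietness assumption,
\[
\|Z[r']\|^q\le(1+\nn)\,\|Z[r]\|^q\,\chi(r')/\chi(r-2w).
\]
(b) If $\mu$ is localized at scale $r$, and $\nu$ is a terminal field of length $n$, then
\[
\|\mu\nu\|^q=(1+\eps)\,\|Z[r+w]\|^q\,\mathcal N/\chi(r).
\]
Here $\mathcal N=\chi_n$, $\chi_n^2\|g_n\|^q$ or $\chi_n\|g_{n+j}\|^q$, for type (m), (p) or (s) respectively.

(c) If $n=T(s)$ and $\sigma,j\in[T(s-5w),T(s-w)]$, then $\E|g_\sigma\cZ_{n-\sigma}G^j-g_{n+j}|=o(1)$.
\end{lemma}
\begin{proof}
By Jensen's inequality and (S), applied to $W_n$,
\begin{equation}\label{e.smooth}
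\|g_{T(r)}\cZ_m1\|^q\le(1+\nn)\,\chi_n/\chi(r-w)\qquad\text{if }m+T(r)+T(r-w)\le n .
\end{equation}
Now switch off the $T(r-w)$ steps before $T(r)$, using (T). The triangle inequality gives
\begin{equation}\label{e.cut}
\|Z_n(\mu)\|\le\|Z[r]\|\,\|g_{T(r-w)}\cZ_{n-T(r)}1\|+\nn|\mu| .
\end{equation}
This proves (a), and the upper bound in (b) for type (m). For the lower bound let $\sigma=T(r+2w)$ and $m=n-T(r+w)-\sigma$. Jensen's inequality and (S) give $\|Z_n\|\ge\|Z[r+w]\|\,\|g_\sigma\cZ_m1\|-\nn|\mu|$. Also \eqref{e.cut}, for $\one_0$ at scale $r+3w$, gives $\|g_\sigma\cZ_m1\|^q\ge(1-\nn)\chi_n/\chi(r+3w)$.

Next let $n=T(s)$, let $\sigma$ be as in (c), and let $j\ge1$. We claim that
\begin{equation}\label{e.llt}
\mathfrak m(n):=\|g_\sigma\cZ_{n-\sigma}G^j\|/\|g_n\|\le(1+\eps)Y,\qquad Y=\|(1\cZ_nG^j)(0)\| .
\end{equation}
Put $n'=\eta n$, with $\eta$ a small negative power of $t$. Switch off the $\sigma$ steps after time $n-n'$, by (T). Then switch off all earlier noise, by \eqref{e.slab2}. By \eqref{e.smooth} and \eqref{e.RX}, the increment of mass in \eqref{e.slab2} has norm $\eps$. The error is therefore at most $\eps\,\mathfrak m(n')\|g_{n'}\|$. What remains has norm at most $Y\|g_{n-n'}\|$, by Lemma~\ref{l.p2p}. If the power in $\eta$ is small enough,
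\[
\mathfrak m(n)\le(1+C\eta)Y+\eta\,\mathfrak m(\eta n)+\nn .
\]
Iterate this $C\sqrt w$ times, and finish with $\mathfrak m\le X^C$. The time $n$ shrinks only by a factor $e^{o(w)}$, so (T) remains applicable. This proves \eqref{e.llt}.

For $j$ as in (c), time reversal and \eqref{e.smooth} give $Y\le1+\eps$. By \eqref{e.RX}, the difference in (c) has norm $\eps\|g_n\|$. H\"older's inequality in a large diffusive ball, and first moments outside it, prove (c).

For $j=1$ we have $Y^q=\chi_n$. Cutting as in \eqref{e.cut} at scale $s-w$, and using \eqref{e.llt}, we get
\[
\|\mu\cZ_nG\|^q\le(1+\eps)\,\|Z_n\|^q\,\chi_n\|g_n\|^q .
\]
For the reverse bound, keep only the first and the last $m=T(s-w)$ layers of noise. By (S), the first part gives the factor $Z[s-w]$, whose norm is $(1+\eps)\|Z_n\|$ by (a). At a point $|y|\le w\sqrt n$, the last part gives $g_{n+1}(y)(1\cZ_mG)(y)$, up to $\nn\,n^{-d/2}$ in norm. This uses the local limit theorem and Lemma~\ref{l.stop}(iii). Summing over $y$ gives the matching lower bound. So type (p) reduces to type (m).

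For type (s), make the same cut and remove the remaining noise by \eqref{e.slab2}, with $\nu=G^j$. The lower bound follows from Jensen's inequality and (S).
\end{proof}

\subsection{Loss of memory}

For a terminal field $\nu$, let $\Q_\mu$ be the probability measure proportional to $(\mu\nu)^qd\Pb$. Given $\F[r]$, it is again of this form, with initial measure $\mu[r]$. If $\mu$ is localized, its density on $\F[r]$ is at most $X^C(Z[r]/|\mu|)^q$. So an event $A\in\F[r]$ is negligible for $\Q_\mu$ as soon as $\E[Z[r]^q;A]\le\nn|\mu|^q$. In particular $\mu[r]$ is localized at scale $r+w$ outside a negligible event.

\begin{lemma}\label{l.tilt}
Let $\mu$ be localized at scale $r$, and let $r+w\le r_1\le r_2$. Assume quietness only near $r_2$. Suppose $\chi(r_2+2w)\le(1+\eta)\chi(r_1-2w)$, with $t^{-1/2}\le\eta\le1$.

(a) Outside a negligible event, the density of $\Q_\mu$ on $\F[r_2]$ is independent of $\nu$ up to a factor $1+\eps$.

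(b) On $\F[r_2]$, $\Q_\mu$ is within $C\eta^c$ in total variation of the law proportional to $Z[r_1]^qd\Pb$. Moreover $\Q_\mu(|\log(Z[r_2]/Z[r_1])|>1/4)\le C\eta^c$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l.norm}(b) to $\mu[r_2]$. Up to a factor $1+\eps$, the density is proportional to $\E[Z[r_2+2w]^q\mid\F[r_2]]$. This is (a). By Lemma~\ref{l.norm}(a) and \eqref{e.RX}, $\|Z[r_2+2w]-Z[r_1]\|\le C\eta^{1/2}\|Z[r_1]\|$. This gives (b).
\end{proof}

The error in Lemma~\ref{l.tilt} is a small power of $t$. We will have to condition on events of probability about $t^{-2}$, so we need the following stronger statement for ratios.

\begin{lemma}\label{l.memory}
Let $\mu\le\mu'$ be supported in $B_r$, with $|\mu'|\le e^{t^2}|\mu|$. Outside a $\Q_\mu$-negligible event,
\[
\frac{\mu'\nu}{\mu\nu}=(1+\nn)\,\frac{|\mu'[r+\ell]|}{|\mu[r+\ell]|}.
\]
\end{lemma}
\begin{proof}
Write $\hat\mu=\mu/|\mu|$. Say that two measures have \emph{merged} at time $n$ if $|\hat\mu_n-\hat\mu'_n|\le e^{-cw}$, for a small fixed $c$. Steps 1 and 2 are under $\Pb$.

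\emph{Step 1.} Let $\mu,\mu'$ be probability measures localized at scale $r$. We show that
\[
\E\inf_{\lambda\ge0}|\mu'_n-\lambda\mu_n|=\nn\qquad\text{for }n\ge T(r+4w^2).
\]
Let $r_i=r+3iw$ for $1\le i\le w$. Switch off $T(r_i-w)$ steps on each side of time $T(r_i)$, and discard the mass outside $B_{r_i+w}$ at that time. By (T), the expected $\ell^1$ error is negligible.

In the modified model the kernels $\mathcal K_i$ between consecutive times $T(r_i)$ are independent. By Lemma~\ref{l.norm}(c), $\E|m\mathcal K_i|\le|m|/8$ for every signed $m$ of total mass zero supported in $B_{r_i+w}$. Apply this to $m_i=\mu'[r_i]-|\mu'[r_i]|\,\hat\mu[r_i]$. Since $|m_{i+1}|\le2|m_i\mathcal K_i|$, we get $\E|m_{i+1}|\le\E|m_i|/4$. The claim follows.

\emph{Step 2.} Let $\mu,\mu'$ be arbitrary, and let $n=T(r+5w^2)$. Cut $(\frac12T(r+3w),T(r+3w)]$ into intervals of length $T(r+2w)$. By Lemma~\ref{l.stop}(ii), the decreasing function $\E\log Z(\mu')$ drops by $\nn$ on one of them, say $(m,m']$. Hence $Z_{m'}(\mu')\ge Z_m(\mu')/2$ with probability $1-o(1)$.

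Condition on the noise up to time $m$, and apply (T) to the last $T(r+w)$ steps of this interval. Then \eqref{e.smooth} and \eqref{e.RX} show that $|Z_n(\mu')-Z_{m'}(\mu')|$ has conditional mean at most $\eps Z_m(\mu')$. So $Z_n(\mu')\ge Z_m(\mu')/4$ with probability $1-o(1)$. Now apply Step 1 from time $m$. With probability $1-o(1)$, either the measures have merged at time $n$, or one of them was not localized at scale $r+4w$ at time $m$.

\emph{Step 3.} We return to $\Q_\mu$. By Lemma~\ref{l.stop}(iii), the mass of $\mu'[r']$ outside $\frac12B_{r'+w}$ has norm at most $\exp(-e^{cw})|\mu'|$. So outside a negligible event, both measures are localized at scale $r'+w$ at every integer time $T(r')$ with $r\le r'\le r+\ell$.

Take $w$ consecutive intervals of scales, each of length $6w^2$, starting at $r$. Condition on the past at the start of one of them. By Lemma~\ref{l.tilt}(b), the noise in that interval, after its first $2w$ scales, is untilted up to $o(1)$ in total variation. By Step 2, merging or a failure of localization occurs there with conditional probability at least $1/2$. So outside a negligible event the measures merge at the end of one of these intervals.

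Condition on the first such time, and let $\nu'$ be the remaining field. Markov's inequality gives
\[
\Q_{\hat\mu}\big(|(\hat\mu'-\hat\mu)\nu'|>\eta\,\hat\mu\nu'\big)\le\eta^{-q}X^C|\hat\mu'-\hat\mu|^q .
\]
The same bound holds with $\nu'$ replaced, inside the event, by the total mass at scale $r+\ell$. Take $\eta=e^{-cw/2}$. Both ratios in the lemma then equal the ratio of masses at the merging time, up to a factor $1+\nn$.
\end{proof}

\section{Proof of Propositions~\ref{p.flow} and~\ref{p.aux}}\label{s.props}

We return to the marked point, with $k=1$ or $2$. Now $\F[r]$ is generated by the central layer and the first $T(r)$ layers on each side. Write $a[r]$ and $b_{r'}[r]$ for the quantities computed with fields of type (m) and length $T(r)$. Set
\[
Y_r=\log a[r],\qquad\vartheta_r=\Big(\frac{a[r+\ell]}{b_r[r+\ell]}\Big)^{2-p},\qquad S(r)=\frac{\E[\vartheta_r\,a[r+2\ell]^q]}{\E\,a[r+2\ell]^q}.
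\]
The variable $\vartheta_r\in[0,1]$ is $\F[r+\ell]$-measurable and does not depend on $z$. It measures whether the marked point carries a good share of the mass passing through $B_r$.

Under $\Q$ the two sides are independent, and Lemma~\ref{l.tilt} applies to each. Apply Lemma~\ref{l.memory} to one side given the other, and then to the other side. Its condition on masses fails with negligible probability, by Markov's inequality. We obtain
\begin{equation}\label{e.adapt}
\theta_r^{2-p}=(1+\nn)\vartheta_r\ \text{ outside a negligible event},\qquad\Q\vartheta_r=(1+\eps)S(r)+\nn .
\end{equation}
Since $\theta_r$ decreases in $r$, so does $\vartheta_r$, up to negligible errors. Hence $S(r')\le(1+\eps)S(r)+\nn$ for $r'\ge r$. Also $\theta^{2-q}=(1+\eps)\theta^{2-p}+\nn$ for all $\theta\in[0,1]$.

\subsection{When the marked point dominates}

The next lemma says, roughly, that $\theta_r$ stays constant while $Y_r>r$, and collapses once $Y_r<r$.

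\begin{lemma}\label{l.dom}
The following hold outside $\Q$-negligible events.

(a) If $r\le r'$ and $Y_{r-w}\ge r'+2w$, then $\theta_{r'}=(1+\nn)\theta_r$. We may replace $\theta_{r'}$ by $\theta_\infty$ if $U$ has length $T(r')$ and is of type (p), or of type (s) with $j\le3T(r')$.

(b) $\Q\big(b_r[r+\ell]\le|B_r|/2\mid\F[r-w]\big)\le\eps$.
\end{lemma}
\begin{proof}
(a) Let $\mathcal C$ be the cylinder over $\frac12B_r$ that extends $T(r-w)$ layers from the central one. Consider the paths from $0$ that leave $\mathcal C$ sideways, and the paths from outside $B_r$ that enter it. By Lemma~\ref{l.stop}(iii) they contribute at most $\exp(-e^{cw})$ in norm, and we discard them. Given $\phi$, the variables $a[r-w]$ and $b_{r'}-b_r$ are now independent. Hence
\[
\Q\big(b_{r'}-b_r\ge\eta a,\ Y_{r-w}\ge r'+2w\big)\le\eta^{-q}\,\frac{\E(b_{r'}-b_r)^q}{\E a^q}\,X^Ce^{-q(r'+2w)} .
\]
The fraction is at most $X^Ce^{qr'}$. In the case of $\theta_\infty$, first restrict $x'$ to $B_{r'+w}$, at negligible cost. For each $x'$, $b_\infty$ is a partition function with $q$-th moment at most $X^C$. Also $\E a^q\ge ce^{-(q-1)r'}$. So the fraction is at most $X^Ce^{qr'+w}$. Take $\eta=e^{-w/2}$.

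(b) Switch off the layers of $\F[r-w]$. By \eqref{e.slab1} and Lemma~\ref{l.p2p}, the change in $b_r[r+\ell]$ has $q$-th moment at most $X^CT(r-w)|B_r|=\nn|B_r|^q$. What remains is independent of $\F[r-w]$. It is within $\eps|B_r|$ of $|B_r|$ in norm, by \eqref{e.smooth} and \eqref{e.RX}. So the claim holds under $\Pb$. The event is decreasing in the noise, and the density of $\Q$ is increasing. Apply Harris' inequality twice, first given $\F[r-w]$ and then on $\F[r-w]$. This transfers the claim to $\Q$.
\end{proof}

\begin{lemma}\label{l.weighted}
Let $r+4\ell\le r'$. Suppose that $\chi$ grows by a factor at most $1+\eta$ on $[r-5\ell,r'+3\ell]$, with $t^{-1/2}\le\eta\le1$, and that all subintervals of length $20\ell$ are quiet. Put $y=Y_{r+2\ell}$ and $\mathcal E=\eps S(r-4\ell)+\nn$. Then for $A\in\F[r+2\ell]$ and $r''\in[r+3\ell,r'+2\ell]$,
\begin{align}
\Q[\vartheta_r;\,y\le r-\ell]&\le\mathcal E,\label{e.w1}\\
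\Q[|\vartheta_r-\vartheta_{r'}|;\,y\ge r'+\ell]&\le\mathcal E,\label{e.w2}\\
\Q[\vartheta_r;\,A,\ |Y_{r''}-y|>1]&\le C\eta^c\,\Q[\vartheta_r;A]+\mathcal E,\label{e.w3}\\
\Q[\vartheta_{r'};\,y\le r'-\ell]&\le C\eta^c\,\Q[\vartheta_r;\,y\le r'-\ell]+\mathcal E.\label{e.w4}
\end{align}
\end{lemma}
\begin{proof}
The weight $\vartheta_r$ is dominated by $\vartheta_{r-4\ell}$, which is $\F[r-3\ell]$-measurable. So an event with conditional probability $\eps$ given $\F[r-3\ell]$ has $\vartheta_r$-weight at most $\mathcal E$. By Lemma~\ref{l.tilt}(b), we may therefore assume that $Y_{r-w}$, $Y_{r+\ell}$ and $Y_{r+3\ell}$ are within $1/2$ of $y$.

Now \eqref{e.w1} follows from Lemma~\ref{l.dom}(b), and \eqref{e.w2} from Lemma~\ref{l.dom}(a). For \eqref{e.w3}, apply Lemma~\ref{l.tilt}(b) given $\F[r+2\ell]$, between the scales $r+3\ell$ and $r''$. For \eqref{e.w4}, use \eqref{e.w3} with $r''=r'+\ell$, and Lemma~\ref{l.dom}(b) at $r'$.
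\end{proof}

Let $U$ be of type (p) and length $T(s)$. If $k=2$, let $V$ have length at least $T(s-w)$. Then for $r\le s-4\ell$,
\begin{equation}\label{e.sand}
S(s+2\ell)-\eps S(s-8\ell)-\nn\le\Q\theta_\infty^{2-q}\le(1+\eps)S(r)+\nn .
\end{equation}
The upper bound follows from $\theta_\infty\le\theta_r$ and \eqref{e.adapt}. It needs quietness only near $r$ and just below $s$.

For the lower bound, assume $[s-10\ell,s+10\ell]$ is quiet, and take $r=s-4\ell$. The proof of \eqref{e.w2} gives $\Q\theta_\infty^{2-q}\ge\Q[\vartheta_r;y\ge s+\ell]-\mathcal E$. By Lemma~\ref{l.tilt}(a) we may compute the right side with longer fields of type (m). Then \eqref{e.w4} with $r'=s+2\ell$ concludes. The same proofs work for type (s), with $j\le3T(s)$ in the lower bound.

By \eqref{e.dn}, \eqref{e.g} and Lemma~\ref{l.norm}(b), there is a continuous $\kappa_1(\beta)>0$ such that
\begin{equation}\label{e.slope}
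\partial_s\log\chi(s)=(1+\eps)\,\kappa_1\,\E\xi^q\,\chi(s)e^{-zs}\,\Q\theta_\infty^{2-q}\qquad(k=1).
\end{equation}
In the same way, the term $n=T(s)$ of \eqref{e.db}, divided by $\chi_N$, equals
\begin{equation}\label{e.term}
(1+\eps)\,\frac{\kappa_2}{\alpha n}\,\E\xi^q\,\chi(s)^2e^{-zs}\,\frac{\chi_{N-n-1}}{\chi_N}\,\Q\theta_\infty^{2-q}\qquad(k=2).
\end{equation}

\subsection{Propagation of quietness}

\begin{lemma}\label{l.quiet}
Make no quietness assumption. Let $t/(2w)\le h\le t$ and $t+h\le t'\le t\log^2t$, with $t'\le Mt$ if $z<0$. Suppose $\chi(t')\le\min\{e^{\sqrt w},w\chi(t)\}$, and put $\Gamma=h^{-1}\log(\chi(t+h)/\chi(t))$. Then there is $r\in[t,t+h]$ with $\chi(r)e^{-zr}S(r)\le C\Gamma+\nn$ for $k=1$, and
\[
\partial_s\log\chi(s)\le C\Gamma\,\frac{\chi(s)}{\chi(t)}\,e^{-z(s-r)}+\nn,\qquad s\in[t+h,t'] .
\]
Here $C$ does not depend on $M$.
\end{lemma}
\begin{proof}
Choose an interval $I\subset[t,t+h/2]$ of length $t^{1/4}$ on which the mean slope of $\log\chi$ is at most $4\Gamma$. It is quiet. By \eqref{e.adapt}, $S$ agrees on $I$ with a decreasing function bounded by $1$, up to the stated errors. Such a function halves only $O(w)$ times before it becomes negligible. So $S(r)\le4S(r+10\ell)+\nn$ outside a set of $r$ of measure $O(w\ell)$.

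Pick such an $r$ in the middle third of $I$, with slope at most $C\Gamma$ at $r+8\ell$. The lower bound in \eqref{e.sand}, with \eqref{e.slope}, gives the first claim. The upper bound in \eqref{e.sand} gives the second claim at each $s\ge r+4\ell$ for which $[s-\ell,s]$ is quiet. The bound obtained is $t^{-1+o(1)}$, far stronger than quietness. By continuity it propagates from $I$ up to $t'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p.flow}]
Lemma~\ref{l.quiet}, with $h=t/(2w)$, gives the slope bound. So all the quietness assumptions hold above $t+t/(2w)$. Let $t^{-c_1}$ bound the errors $\eps$ in the lemmas above. Define a grid by $r_0=1$ and $r_{j+1}=r_j+K_j$, where $K_j=r_j^{1-c_1/2}$. Over a bounded number of steps, $\chi$ and $e^{zs}$ vary by a factor $1+O(\eta)$, with $\eta=t^{-c_1/2+o(1)}$.

Take for $\Q$ the fields of type (m) and length $T(t')$. Let $r=r_j$, $r'=r_{j+1}$ and $y=Y_{r+2\ell}$, and put $P_j=\Q[\vartheta_r;\,y\le r'+\ell]$. By \eqref{e.w4} at $r_{j+2}$,
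\begin{equation}\label{e.P}
P_j\le2\big(S(r_j)-S(r_{j+2})\big)+\mathcal E .
\end{equation}
By \eqref{e.w1}--\eqref{e.w3},
\[
S(r)-S(r')=\Q\big[(\vartheta_r-\vartheta_{r'})_+;\ |Y_{r'+2\ell}-r|\le2K_j\big]+O(\eta^cP_j+\mathcal E),
\]
and both sides are at most $CP_j+\mathcal E$. By Lemma~\ref{l.tilt}(b), given $\F[r'-3\ell]$, we may replace $\Q$ here by the tilt by $a[r'+2\ell]^q$, at cost $\mathcal E$. On the event in question, $a[r'+2\ell]^z=e^{zr}(1+O(\eta))$. So the loss is described by a number that does not depend on $z$, namely
\[
\lambda_j=\kappa_k\,\E\big[(\vartheta_r-\vartheta_{r'})_+\,a[r'+2\ell]^p;\ |Y_{r'+2\ell}-r|\le2K_j\big].
\]
Set $\Lambda_k=\sum_j\lambda_j\delta_{r_{j+1}}$ and
\[
A_j=\kappa_ke^{-zr_j}\,\E\big[\vartheta_{r_j}a[r_j+2\ell]^q\big].
\]
Let $A^*$ be the largest $A_j$ in the range considered, including a few preceding steps. Multiply the last display by $\kappa_ke^{-zr}\E\xi^q\chi(r)^k$, and let $\bar P_j$ be $P_j$ times this factor. We get
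\begin{equation}\label{e.step}
A_{j+1}-A_j=A_j\Big(k\log\frac{\chi(r_{j+1})}{\chi(r_j)}-zK_j\Big)-\lambda_j+O\big(\eta^c\bar P_j+(t^{-c_1}+\eta^2)A^*+\nn\big).
\end{equation}
There are $O(t^{c_1/2})$ steps. By \eqref{e.P}, $\sum_j\bar P_j\le t^{o(1)}A^*+\nn$. For $k=1$, Lemma~\ref{l.quiet} gives $A^*\le t^{-1+o(1)}$. Also for $k=1$, \eqref{e.sand} and \eqref{e.slope} give
\begin{equation}\label{e.step2}
\log\frac{\chi(r_{j+1})}{\chi(r_j)}=K_j\Big(A_j+O\big(\bar P_{j-1}+\bar P_j+\bar P_{j+1}+\eta A^*+\nn\big)\Big).
\end{equation}
Summing \eqref{e.step} and \eqref{e.step2} proves \eqref{e.f1}--\eqref{e.f3} for the step functions equal to $A_j$ on $[r_j,r_{j+1})$.

It remains to pass to measures on $[0,\infty)$. For $s\in[r_j,r_{j+1})$ take
\[
\kappa_k\,\E\big[\vartheta_{r_j}a[r_j+2\ell]^p;\ Y_{r_j+2\ell}-r_j+\ell\in dy\big],\qquad y\ge0 .
\]
Let $F$ (for $k=1$) and $H$ (for $k=2$) be its Laplace transform. By \eqref{e.w1}, this differs from $A_j$ by at most $\eps A_{j-1}+\nn$. Iterating this bound over $w$ steps gives $A^*\le CH^*+\nn$ for $k=2$. So the three equations hold as stated.

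The upper bound on $H$ follows from $\vartheta\le1$. At $z=0$, \eqref{e.adapt} gives $A_j=\kappa_k\E[a^2b_{r_j}^{p-2}]+\nn$, with fields of length $T(r_j+2\ell)$. The function $a^2b^{p-2}$ is jointly convex, and the case $k=1$ is obtained from $k=2$ by switching off noise. This gives the lower bound on $H^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.aux}]
(a) Let $t'$ be the first scale with $\chi(t')=2\chi(2t)$, capped at $t\log^2t$. Lemma~\ref{l.quiet} with $h=t$ gives
\[
\log\frac{\chi(t')}{\chi(2t)}\le\frac{CC_0\log C_0}{zt}+\nn .
\]
This is less than $\log2$ if $C_1$ is large. So $\chi(t\log^2t)\le2Mt$. Beyond that scale, \eqref{e.crude} shows that $\chi$ never doubles again.

(b) As in Section~\ref{s.proof}, $H(s,z)\le Cs$ for the given $z$. Let $N=T(t)$, and fix a small $\gamma_0>0$. We split the sum \eqref{e.db}, divided by $\chi_N$, into four ranges.
\begin{itemize}
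\item The terms with $n\le T(t^{\gamma_0})$ contribute at most $t^{C\gamma_0}\le t$, by Lemma~\ref{l.p2p}.
\item The terms with $N-n\le T(t-w)$ contribute $\nn$, by the same lemma.
\item The other terms with $n\ge N/2$ contribute $O(t)$, by \eqref{e.term} and \eqref{e.sand}.
\item For the remaining $n=T(s)$ we have $X\le Ct\le e^{\sqrt{w(s)}}$ and $\chi_{N-n-1}/\chi_N=1+O(t^{-1/2})$. So \eqref{e.term} and \eqref{e.sand} apply at scale $s$. As in \eqref{e.step2}, each range $[s,2s]$ contributes $\int_s^{2s}H+O(s^{2-\varrho})$.
\end{itemize}
Summing over dyadic ranges proves (b).

(c) Let $n=T(s)$. As in \eqref{e.dn},
\[
\E\X_s^q-1=\tfrac12q(q-1)\beta^2\sum_{m<n}\E a^q\,\Q\theta_\infty^{2-q},
\]
where $k=1$ and $U=\cZ_mG^{n+1}$ is of type (s). The terms with $m\le T(s-w)$ are negligible in total, by Lemma~\ref{l.p2p}. For the others, $\E a^q\asymp\chi(s)e^{-zs}/n$ by Lemma~\ref{l.norm}(b). Apply the upper bound of \eqref{e.sand} to all of them, and the lower bound to those with $m\ge n/2$.
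\end{proof}

\appendix
\section{Technical lemmas}

The proofs here use only \eqref{e.JL} and Section~\ref{s.prelim}. For a partition function $Z$ of mean one, let $d\tP=Z\,d\Pb$. Under $\tP$ the noise is shifted by $\beta$ along an independent walk, the \emph{spine}. Seen from the spine, disjoint time blocks are independent. For every event $E$,
\begin{equation}\label{e.NP}
\tP(Z>A)\ge\tP(E)-A\,\Pb(E).
\end{equation}
Let $\A(t,y)=e^{\alpha y}\,\E[\X_t;\,\X_t>e^y]$. For $y>0$ it dominates the function $\A_0$ of Section~\ref{s.proof}.

\begin{lemma}\label{l.double}
There is $M_0=M_0(d)$ such that, if $h\ge1$ and $h\int_h^{2h}\A(t,y)dy\ge M_0$, then $|\ff(\beta)|\ge c/T(t+6h)$.
\end{lemma}
\begin{proof}
Let $\sigma=T(t)$ and $\X_{j,v}=G^\sigma(v,\cdot)\cZ_{j\sigma,(j+1)\sigma}1$. In block $j$, let $v$ range over a grid of mesh about $\sqrt\sigma$, with an independent uniform shift.

Under $\tP$, select the grid point $v$ with probability $c\,\sigma^{d/2}g_\sigma(S_{j\sigma}-v)$, and select none with the remaining probability. Let $U_j=\log\X_{j,v}$, or $-\infty$ if none is selected. Because of the uniform shift, the $U_j$ are i.i.d. With a fixed positive probability, $U_j$ has the size-biased law of $\log\X_t$.

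\emph{Step 1.} We show that there is $M_1$ such that
\begin{equation}\label{e.FS}
\A(t,y)\ge M_1\quad\Longrightarrow\quad|\ff|\ge c/T(t+y).
\end{equation}
Put $\pi=e^{-\alpha y}\A(t,y)$, $N=\lceil R/\pi\rceil$ and $n=N\sigma$. Let $E$ be the event that $\X_{j,v}>e^y$ for some $j<N$ and some grid point with $|v|\le R\sqrt n$. Then
\[
\Pb(E)\le CR^dN^{1+d/2}\pi e^{-y}\le C_RM_1^{-d/2}.
\]
If the spine starts in the central cube of side $\sqrt n$, then $\tP(E^c)\to0$ as $R\to\infty$, uniformly. Let $\psi=\one_{E^c}+\Pb(E)\one_E$. Then $\E\psi^{-1}\le2$, and $\widetilde\E\psi\le\eta$, where $\eta$ is as small as we like.

Decompose $W_{mn}$ according to the cubes of side $\sqrt n$ visited at times $n,2n,\dots,mn$. Apply the Cauchy--Schwarz inequality to each term, with the product of the corresponding translates of $\psi$. This gives
\[
\E W_{mn}^{1/2}\le\Big(\sum_{v\in\Z^d}\big(2\min\{\eta,Ce^{-c|v|^2}\}\big)^{1/2}\Big)^m\le e^{-m}.
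\]
Hence $\ff\le-2/n$, and $n\le CT(t+y)$.

\emph{Step 2.} Suppose $h\int_h^{2h}\A(t,\cdot)\ge\mathcal M\ge1$, and $h\ge h_0$ is large. We show that one of the following holds:
\begin{itemize}
\item \eqref{e.FS} applies at $t$, with some $y\le2h$;
\item $\frac h2\int_{h/2}^h\A(t+s,\cdot)\ge c\mathcal M^2$, for some $s\le2h$.
\end{itemize}
Choose $I=[y_1,y_1+h/100]\subset[h,2h]$ with $\int_I\A\ge\mathcal M/(100h)$. Let $s=y_1-h/4$, and use $N=T(s)$ blocks. If $Ne^{-\alpha y_1}\A(t,y_1)\ge1$, then $\A(t,y_1)\ge e^{\alpha h/4}\ge M_1$ and \eqref{e.FS} applies. Assume the opposite.

Consider the pairs $i<j<N$ with $s_{ij}:=\frac d2\log(j-i)\in[s-h/5,s-h/10]$. Let $U,U'$ be independent, with the size-biased law of $\log\X_t$. Put
\[
\mathsf n(y)=\sum_{i<j}\tP\big(U,U'>y_1,\ U+U'>y+s+s_{ij}\big).
\]
Let $E_y$ be the event that these inequalities hold for $\log\X_{i,v}$ and $\log\X_{j,v'}$, for some such pair and some grid points with $|v|\le C\sqrt{N\sigma}$ and $|v'-v|\le C\sqrt{(j-i)\sigma}$. There are $O(e^{s+s_{ij}})$ choices of $v,v'$. A union bound gives $\Pb(E_y)\le Ce^{-y}\mathsf n(y)$.

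Under the size bias by $\X_{t+s}$, count the successful pairs along the spine. Without the spatial constraints, this count has mean of order $\mathsf n(y)$. Its second moment is at most $C\mathsf n(y)$, since the expected number of $j$ with $U_j>y_1$ is at most one. Given the blocks $i$ and $j$, the spatial constraints hold with probability at least $1/2$, unless a displacement in one of these blocks exceeds $e^{h/(2d)}\sqrt\sigma$. The second moment method gives $\tP(E_y)\ge c\,\mathsf n(y)-\exp(-e^{ch})$. By \eqref{e.NP},
\[
\A(t+s,y-C)\ge c\,e^{\alpha y}\mathsf n(y)-\exp(-e^{ch}),\qquad 0\le y\le h .
\]
Let $\Psi(U)=\int_Ie^{\alpha y}\one_{y<U}dy$, so that $\widetilde\E\Psi(U)=\int_I\A$. A direct computation shows that
\[
\alpha\,\Psi(U)\Psi(U')\le\one_{U,U'>y_1}\int_{I+I}e^{\alpha y}\one_{y<U+U'}\,dy .
\]
Also $I+I-s-s_{ij}\subset[0.6h,0.8h]$. Therefore
\[
\int_{0.6h}^{0.8h}e^{\alpha y}\mathsf n(y)\,dy\ge c\sum_{i<j}\frac1{N(j-i)}\Big(\int_I\A\Big)^2\ge\frac{c\mathcal M^2}h .
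\]
This proves the second alternative.

\emph{Step 3.} If $M_0$ is large, then $cM_0^2\ge M_0$, and we may iterate Step 2, halving $h$ each time. The scale increases by at most $4h$ in total. If $h$ falls below $h_0$, then $\A\ge M_0/h_0^2\ge M_1$ at some point. In every case \eqref{e.FS} applies.
\end{proof}

\begin{lemma}\label{l.entry}
At $\beta_c$ there are arbitrarily large $t$ with $\log\chi(t,0)\le\frac12\sqrt{w(t)}$.
\end{lemma}
\begin{proof}
Suppose not. Take $t'$ large, and put $T'=T(t')$ and $L'=\chi(t',0)$. We have
\[
L'=\int\alpha e^{\alpha y}\,\tP(\log W_{T'}>y)\,dy .
\]
The integrand is bounded, by \eqref{e.JL}. The range $y>CL'$ contributes at most $L'/10$, by Lemma~\ref{l.stop}(i). So there is $y'\in[cL',CL']$ with $\pi:=\tP(\log W_{T'}>y')\asymp e^{-\alpha y'}$.

Let $t=y'/2$, $T=T(t)$ and $L=\chi(t,0)$. After time $T$, take $N=T(y')/T'$ blocks of length $T'$. Then $N\pi\asymp1/T'$. Let $E_y$ be the event that there are a block, a point $|x|\le Ce^{y'/d}$ and a point $|x''-x|\le T'$ such that:
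\begin{itemize}
\item the partition function across the block, started from $x$, exceeds $e^{y'}$;
\item $W_TW'_T>e^y$, where $W'_T$ has length $T$ and starts from $x''$ at the end of the block.
\end{itemize}
Let $\pi_y=\tP(U+U'>y)$, where $U,U'$ are independent with the size-biased law of $\log W_T$. A union bound gives $\Pb(E_y)\le CN\pi\,T'^d\,e^{-y}\pi_y$.

Under $\tP$, use the first successful block along the spine. The spine moves at most $T=e^{y'/d}$ during its first $T$ steps, so $\tP(E_y)\ge cN\pi\,\pi_y$. By \eqref{e.NP}, $\tP(W_\infty>cT'^{-d}e^y)\ge c\pi_y/T'$. Then \eqref{e.JL} gives $e^{\alpha y}\pi_y\le CT'^3$.

Integrate over $0\le y\le CL$. By Lemma~\ref{l.stop}(i) the left side gives at least $cL^2$. Hence $\log L\le Ct'$. But by assumption $\log t\ge c\sqrt{w(t')}$ and $\log L\ge\frac12e^{\sqrt{\log t}}$. This is much larger than $t'$, a contradiction.
\end{proof}

The last lemma is the upper tail bound of \cite{JL2}, with a constant uniform in $\beta$.

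\begin{lemma}\label{l.tail}
If $\beta\in[\beta_c/2,\beta_c]$ and $1<q<q'<\min\{p^*(\beta),2\}$, then $\sup_n\E W_n^q\le C/(q'-q)$, with $C=C(d)$.
\end{lemma}
\begin{proof}
Let $\hat\pi(A)=\Pb(\sup_{n,x}\cZ_n(0,x)\ge A)$. Restarting from the first such point gives $\hat\pi(A)^j\le\hat\pi(A^j)$. By Doob's inequality $\hat\pi(A^j)\le C_\beta A^{-jq'}$. Letting $j\to\infty$, we get $\hat\pi(A)\le A^{-q'}$.

Start $Z$ at any real time from a probability measure whose atoms are at most $\eta$. If $\eta$ is small, then $\E|Z_\infty-1|\le1/8$. At $\beta_c$ this follows by approximating $W_\infty$ in $L^1$ by $W_m$ and computing a variance. For smaller $\beta$ it follows by convexity.

Let $\pi(A)=\Pb(\sup W\ge A)$, in real time, and stop when $W$ reaches $A$. If some site then carries mass $\eta A$, it carries $\eta A/2$ at the next integer time with probability at least $c$. Otherwise $W$ reaches $2A$ with probability at most $1/8$. So $\pi(2A)\le CA^{-q'}+\pi(A)/8$. This gives $\pi(A)\le CA^{-q'}$, and the lemma follows by integration.
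\end{proof}

\begin{thebibliography}{99}
\bibitem{AHM} G.~Alsmeyer, Y.~Hu and B.~Mallein, \emph{The Derrida--Retaux model on a geometric Galton--Watson tree}, arXiv:2502.02991.
\bibitem{BN} Q.~Berger and S.~Nakajima, \emph{Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.
\bibitem{CDDHLS} X.~Chen, V.~Dagard, B.~Derrida, Y.~Hu, M.~Lifshits and Z.~Shi, \emph{The Derrida--Retaux conjecture on recursive models}, Ann. Probab. \textbf{49} (2021); arXiv:1907.01601.
\bibitem{CDDS} X.~Chen, V.~Dagard, B.~Derrida and Z.~Shi, \emph{The critical behaviors and the scaling functions of a coalescence equation}, J. Phys. A \textbf{53} (2020), 195202.
\bibitem{CNN} C.~Cosco, S.~Nakajima and M.~Nakashima, \emph{Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$}, arXiv:2005.12689.
\bibitem{DR} B.~Derrida and M.~Retaux, \emph{The depinning transition in presence of disorder: a toy model}, J. Stat. Phys. \textbf{156} (2014); arXiv:1401.6919.
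\bibitem{GRZ} Y.~Gu, L.~Ryzhik and O.~Zeitouni, \emph{The Edwards--Wilkinson limit of the random heat equation in dimensions three and higher}, Comm. Math. Phys. \textbf{363} (2018).
\bibitem{HMP} Y.~Hu, B.~Mallein and M.~Pain, \emph{An exactly solvable continuous-time Derrida--Retaux model}, arXiv:1811.08749.
\bibitem{J21} S.~Junk, \emph{New characterization of the weak disorder phase of directed polymers in bounded random environments}, Comm. Math. Phys. \textbf{389} (2022).
\bibitem{J22} S.~Junk, \emph{Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase}, arXiv:2202.02907.
\bibitem{J23} S.~Junk, \emph{Local limit theorem for directed polymers beyond the $L^2$-phase}, arXiv:2307.05097.
\bibitem{JL1} S.~Junk and H.~Lacoin, \emph{Strong disorder and very strong disorder are equivalent for directed polymers}, arXiv:2402.02562.
\bibitem{JL2} S.~Junk and H.~Lacoin, \emph{The tail distribution of the partition function for directed polymers in the weak disorder phase}, arXiv:2405.04335.
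\bibitem{JL3} S.~Junk and H.~Lacoin, \emph{Coincidence of critical points for directed polymers for general environments and random walks}, arXiv:2502.04113.
\bibitem{JL4} S.~Junk and H.~Lacoin, \emph{Local limit theorem for directed polymers in a random environment in the full weak disorder regime}, arXiv:2611.02998.
\bibitem{JN} S.~Junk and S.~Nakajima, \emph{Equivalence of fluctuations of discretized SHE and KPZ equations in the subcritical weak disorder regime}, arXiv:2410.06801.
\bibitem{L10} H.~Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. \textbf{294} (2010).
\bibitem{L25} H.~Lacoin, \emph{The localization transition for the directed polymer in a random environment is smooth}, arXiv:2505.13382.
\bibitem{LZ} D.~Lygkonis and N.~Zygouras, \emph{Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{58} (2022).
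\bibitem{RX} \'E.~Ricard and Q.~Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. \textbf{44} (2016).
\bibitem{Simon} B.~Simon, \emph{A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. \textbf{150} (1999).
\end{thebibliography}
\end{document}
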